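\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsfonts,amssymb,mathtools,hyperref}
\numberwithin{equation}{section}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Mm}{\mathbf{M}}
\newcommand{\Aa}{\mathfrak{A}}
\newcommand{\Bb}{\mathfrak{B}}
\newcommand{\Cc}{\mathfrak{C}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Exc}{\operatorname{Exc}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Pseudo-effectivity and the global ACC without integrability}
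\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the global ACC in every dimension for lc adjoint structures built from arbitrary distributions, and more generally from any finite collection of Pfaff fields. It follows from a stronger statement: if the canonical divisor of such a structure is pseudo-effective and its coefficients lie in a DCC set, then all the coefficients can be rounded down to a fixed finite set without losing pseudo-effectivity. As an application, pseudo-effective thresholds of Pfaff fields satisfy the ACC.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\mathbb C$.

The global ACC of Hacon, M\textsuperscript{c}Kernan and Xu \cite[Theorem 1.5]{HMX14} says that if the coefficients of a numerically trivial lc pair of fixed dimension lie in a set satisfying the descending chain condition (DCC), then they lie in a finite set. It was extended to generalized pairs in \cite{BZ16}, and it yields the ascending chain condition (ACC) for pseudo-effective thresholds \cite{DC16}.

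For lc foliated triples, the global ACC was proved in dimension two in \cite{Che22}, and in dimension three in \cite{LLM23} for rational coefficients and by Liu, Meng and Xie \cite[Theorem 1.1]{LMX24} for real coefficients. In higher dimension, \cite{CHLX23} settled the algebraically integrable case. Recently Cascini, Liu, Spicer and Svaldi \cite[Theorems 2.2, 2.6, 2.7]{CLSS26} proved the global ACC and the ACC for pseudo-effective thresholds for the adjoint divisors $(1-t)K_X+tK_\Ff$, again for algebraically integrable $\Ff$. These proofs rely on foliated resolution and on the foliated minimal model program (MMP).

We show that no integrability of any kind is needed, and that numerical triviality can be weakened to pseudo-effectivity. A \emph{Pfaff field} on a normal variety $X$ is a saturated rank one subsheaf $\Ff\cong\mathcal O_X(-K_\Ff)$ of $(\wedge^rT_X)^{**}$ for some $r$. Every distribution, integrable or not, gives one by taking its determinant. Twisted differential forms and Poisson structures give further examples. An \emph{adjoint structure} $\Aa$ on a normal projective variety $X$ consists of
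\begin{itemize}
\item Pfaff fields $\Ff_1,\dots,\Ff_k$ and numbers $t_i\ge0$ with $\sum t_i\le1$,
\item an $\Rr$-divisor $B\ge0$, and
\item a b-divisor $\Mm=\sum\mu_j\Mm_j$, where $\mu_j\ge0$ and each $\Mm_j$ is b-nef and b-Cartier,
\end{itemize}
such that
$$K_\Aa:=\Big(1-\sum t_i\Big)K_X+\sum t_iK_{\Ff_i}+B+\Mm_X$$
is $\Rr$-Cartier. The \emph{coefficients} of $\Aa$ are the $t_i$, the $\mu_j$, and the coefficients of the components of $B$. Log canonicity is defined as for foliations (Definition \ref{defn: structure}).

\begin{thm}\label{thm: global acc}
Let $d$ be a positive integer and $\Gamma\subset(0,1]$ a DCC set. There is a finite set $\Gamma_0\subset\Gamma$ with the following property. If $\Aa$ is an lc adjoint structure of dimension $d$ with coefficients in $\Gamma$ and $K_\Aa\equiv0$, then:
\begin{enumerate}
\item the coefficients of $B$ belong to $\Gamma_0$;
\item $\mu_j\in\Gamma_0$ unless $\Mm_j\equiv0$;
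\item $t_i\in\Gamma_0$ unless $K_X-K_{\Ff_i}$ is pseudo-effective. If $k=1$, then $t_1\in\Gamma_0$ unless $K_{\Ff_1}\equiv K_X$.
\end{enumerate}
\end{thm}

The main theorem of \cite{LMX24} is the case where $d\le3$, $k=t_1=1$, $\Mm=0$, and $\Ff_1$ is a foliation. We deduce Theorem \ref{thm: global acc} from the next result, which puts no restriction on the numerical dimension. Write $v$ for the vector of coefficients of $\Aa$, and $K(v')$ for the divisor obtained from $K_\Aa$ by replacing $v$ with $v'$.

\begin{thm}\label{thm: rounding}
Let $d$ be a positive integer and $\Gamma\subset(0,1]$ a DCC set. There are a finite set $\Gamma_0\subset\Gamma$ containing $\min\Gamma$ and a number $\delta>0$ with the following property. Let $\Aa$ be an lc adjoint structure of dimension $d$ whose coefficient vector $v$ has entries in $\Gamma$. Let $v^\flat$ be obtained by rounding every entry of $v$ down to $\Gamma_0$.
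\begin{enumerate}
\item If $K_\Aa$ is pseudo-effective, then so is $K(v')$ whenever $v^\flat\le v'\le v$.
\item If $K_\Aa$ is big, then so is $K(v')$ whenever $v'\le v$ and $\|v-v'\|\le\delta$.
\end{enumerate}
\end{thm}

Here $\|\cdot\|$ is the maximum norm, and the length of $v$ is not assumed to be bounded. For example, if an lc Pfaff field has big canonical divisor, then $(1-\delta)K_\Ff+\delta K_X$ is big for some $\delta>0$ depending only on $d$. See \cite{SS23} for foliated surfaces and \cite{CLSS26} for algebraically integrable foliations.

\begin{cor}\label{cor: pet}
Fix $d$ and a DCC set $\Gamma\subset(0,1]$, and let $\Ff$ run over the Pfaff fields on normal projective varieties $X$ of dimension $d$. Each of the following sets of numbers satisfies the ACC.
\begin{enumerate}
\item $\inf\{s\ge0\mid K_\Ff+B+sD\text{ is pseudo-effective}\}$, where $B$ and $D$ have coefficients in $\Gamma$, $D$ is $\Rr$-Cartier, $(X,\Ff,B+D)$ is lc, and $K_\Ff+B+D$ is pseudo-effective.
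\item $\inf\{s\ge0\mid(1-s)K_X+sK_\Ff\text{ is pseudo-effective}\}$, where $X$ and $\Ff$ are lc and $K_\Ff$ is pseudo-effective.
\end{enumerate}
\end{cor}

\begin{rem}
The example $\Ff_i=\det T_X$ shows that Theorem \ref{thm: global acc}(3) needs an exceptional case. For $k\ge2$ we do not prove that it can be narrowed to $K_{\Ff_i}\equiv K_X$. Our argument gives no explicit $\Gamma_0$ or $\delta$.
\end{rem}

\noindent\textit{Idea and sketch of the proof}. A Pfaff field need not have leaves, and we use no resolution or adjunction theory for it. Every MMP below is an MMP of an ordinary or generalized pair.

Campana and P\u aun \cite{CP19} showed that pseudo-effectivity passes from $K_Y+S$ to the log canonical divisor of any Pfaff field on a log smooth pair $(Y,S)$. Our first step refines this: if a component of $S$ is not in the negative part of the first divisor, then it is not in the negative part of the second (Theorem \ref{thm: transfer}). We solve a Monge--Amp\`ere equation whose right-hand side has a small mass escaping to that component. We then test the Bochner inequality against the derivative of the solution with respect to this mass.

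This refinement tells us which divisors an ordinary MMP must contract. When $K(v')$ is not pseudo-effective, it produces a Mori fiber space on which $K(v')$ is negative and a nearby structure is lc (Proposition \ref{prop: mfs}).

On the general fiber we choose a bounded complement $\Delta$. Applying Theorem \ref{thm: transfer} again, we replace each Pfaff field by an effective $\Qq$-divisor which has the same effect on every lc place of $\Delta$. The denominators of this divisor are not controlled, so \cite{HMX14} does not apply. It does satisfy an integrality condition along the lc places, and we show that this is enough (Theorem \ref{thm: perturb}).

\medskip

\noindent\textit{Structure of this paper}. Section \ref{sec: prelim} fixes notation and collects the results we quote. Section \ref{sec: transfer} proves Theorem \ref{thm: transfer}. Section \ref{sec: models} constructs dlt modifications and Mori fiber spaces. Section \ref{sec: perturb} proves Theorem \ref{thm: perturb} and does not involve Pfaff fields. Section \ref{sec: proofs} proves the main results.

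\section{Preliminaries}\label{sec: prelim}

We use the MMP for pairs and generalized pairs as in \cite{BCHM10} and \cite[Section 4]{BZ16}.

\subsection{Sets and divisors}
We often use that the negative elements of an ACC set are bounded away from $0$. The \emph{standard coefficients} are $1$ and the numbers $1-\frac1m$ with $m\in\Zz_{>0}$.

For a prime divisor $E$ over $X$ and an $\Rr$-Cartier divisor $D$, we write $E(D)$ for the coefficient of $E$ in the pullback of $D$. Log discrepancies are denoted by $A_X(E)$ and $A_{X,\Delta}(E)$. An \emph{lc place} of $(X,\Delta)$ is a divisor with $A_{X,\Delta}(E)=0$; it may lie on $X$.

An $\Rr$-divisor $D$ on a normal projective variety is \emph{pseudo-effective} if $D+H$ is $\Rr$-linearly equivalent to an effective divisor for every ample $\Rr$-divisor $H$. It is \emph{big} if some $D-H$ is pseudo-effective, and $D\equiv0$ means that $\pm D$ are pseudo-effective. These notions are preserved by birational pushforward, and are the usual ones when $D$ is $\Rr$-Cartier.

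For a pseudo-effective $\Rr$-Cartier divisor $D$, let $\sigma_E(D)$ be the asymptotic multiplicity and $N_\sigma(D)$ the negative part \cite[Chapter III]{Nak04}. The function $\sigma_E$ is homogeneous, subadditive, lower semicontinuous, continuous on big classes, and zero on nef classes. If $\pi\colon Y\to X$ is a resolution and each component of $F\ge0$ is exceptional or a component of $N_\sigma(\pi^*D)$, then
\begin{equation}\label{eq: sigma}
N_\sigma(\pi^*D+F)=N_\sigma(\pi^*D)+F.
\end{equation}

\subsection{Adjoint structures}
A Pfaff field $\Ff$ is determined by a rational $r$-vector field, so it is defined on every birational model $Y$. Fixing this $r$-vector field and a rational top form gives compatible divisors $K_{\Ff,Y}$ and $K_Y$.

Let $E$ be a prime divisor on $Y$ with local equation $z$, and let $\xi$ generate $\Ff$ at the generic point of $E$. Put $\epsilon_\Ff(E)=0$ if $\iota_{dz}\xi$ vanishes on $E$, and $\epsilon_\Ff(E)=1$ otherwise. Thus $z^{\epsilon_\Ff(E)}\xi$ is a section of $\wedge^rT_Y(-\log E)$ which does not vanish along $E$. For $D=\sum d_EE$ put $D^\Ff=\sum\epsilon_\Ff(E)d_EE$.

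\begin{defn}\label{defn: structure}
In the proofs, an adjoint structure may carry an additional divisor $S$ with standard coefficients, called its \emph{marking}. The coefficients of $S$ are not entries of $v$, and $S=0$ in the introduction. Put
$$N_i(S):=K_X+S-K_{\Ff_i}-S^{\Ff_i},\qquad K_\Aa:=K_X+S+B+\Mm_X-\sum t_iN_i(S).$$
For a prime divisor $E$ on a model $Y$, put $p_i(E):=\mult_E(K_{\Ff_i,Y}-K_Y)+\epsilon_{\Ff_i}(E)-1$ and
\begin{equation}\label{eq: ld}
a(E,\Aa):=1+\mult_E(K_Y+\Mm_Y)+\sum t_ip_i(E)-E(K_\Aa).
\end{equation}
We call $\Aa$ \emph{lc} if $a(E,\Aa)\ge0$ for all $E$. For foliated triples this is the usual condition that all discrepancies are at least $-\epsilon_\Ff(E)$.
\end{defn}

\subsection{Quoted results}

\begin{thm}\label{thm: quoted}
The following statements hold.
\begin{enumerate}
\item \textup{(\cite[Theorem 1.3]{CP19})} Let $(Y,\Delta)$ be a log smooth projective pair with a $\Qq$-boundary such that $K_Y+\Delta$ is pseudo-effective, and let $\rho$ be an adapted cover. Every quotient of a tensor power of $\rho^*\Omega^1(Y,\Delta)$ has non-negative degree on the pullback of every movable class.
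\item \textup{(\cite[Theorem 1.5]{GKKP11})} Let $(X,S)$ be lc with $S$ reduced. A reflexive differential form with log poles along $S$ has at most log poles along every divisor over $X$.
\item \textup{(\cite[Theorems 1.7, 1.8]{Bir19})} Given $d$ and $q$, there is $n$ with the following property. Let $(X,\Theta)$ be a projective klt pair of dimension $d$ whose coefficients are standard or equal to $\frac1q$, and let $X\to Z$ be a contraction with $-(K_X+\Theta)$ ample over $Z$. Then over a dense open subset of $Z$ there is $\Delta\ge\Theta$ such that $(X,\Delta)$ is lc and $n(K_X+\Delta)\sim0$.
\item \textup{(\cite[Theorem 1.1]{Bir21})} For $\epsilon>0$, the $\epsilon$-lc Fano varieties of dimension $d$ are bounded.
\item \textup{(\cite{GZ17}, \cite[Theorem A]{GLZ18})} Let $(W,\omega_0)$ be a compact K\"ahler manifold of dimension $d$, $\gamma>0$, and $\nu\neq0$ a measure with density in $L^p$, $p>1$. The equation $(\omega_0+dd^c\varphi)^d=e^{\gamma\varphi}\nu$ has a unique bounded $\omega_0$-psh solution. It lies above every bounded subsolution and below every bounded supersolution, and $L^p$-convergence of densities implies uniform convergence of solutions. A bounded solution also exists for $\gamma=0$ if $\int\nu=\int\omega_0^d$.
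\end{enumerate}
\end{thm}

\begin{lem}\label{lem: monotone}
Suppose that $X$ is $\Qq$-factorial, the marking $S$ is reduced, and $(X,S)$ is lc. Then $a(E,\Aa)$ is an affine function of $v$ which is non-increasing in each entry.
\end{lem}
\begin{proof}
This is clear for $B$, and follows from the negativity lemma for the $\mu_j$. The derivative in $t_i$ is $p_i(E)+E(N_i(S))$. Contraction with top forms identifies $\mathcal O_X(N_i(S))$ with a saturated sheaf of reflexive forms with log poles along $S$. If $N_i(S)$ is Cartier, then $-p_i(E)-E(N_i(S))$ is the order along $E$ of a local generator, viewed as a form with log poles along $E$. This is non-negative by Theorem \ref{thm: quoted}(2). In general, pass to a local index one cover of $N_i(S)$. The pair stays lc, and the order is multiplied by the ramification index.
\end{proof}

\subsection{Two approximation lemmas}
The first lemma is a form of the special Fujita approximation conjectured by Li \cite{Li21} and proved by Trusiani \cite{Tru26}. We include a short proof of what we need.

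\begin{lem}\label{lem: fujita}
Let $L$ be a big $\Qq$-divisor on a smooth projective variety $Y$ of dimension $d$, and let $\varepsilon>0$. There are a resolution $\pi\colon W\to Y$ and a decomposition $\pi^*L\sim_\Qq R+N$, with $R$ ample and $N\ge0$, such that
$$R^d\ge\tfrac12\vol(L),\qquad R^{d-1}\cdot(N+K_{W/Y})\le\varepsilon.$$
We may take $\pi$ to be a log resolution of any given divisor.
\end{lem}
\begin{proof}
Fix $H$ such that $H$ and $H-K_Y$ are ample, and let $m\to\infty$. By \cite[Theorem A]{BFJ09}, $\vol$ is $C^1$ on the big cone with differential $d\langle L^{d-1}\rangle$. Put $L_m=L-H/m$. On some resolution $\pi_1\colon Y_1\to Y$ choose a nef $\Qq$-divisor $P\le\pi_1^*L_m$ such that $P^d$ and $P^{d-1}\cdot\pi_1^*H$ are within $m^{-2}$ of $\vol(L_m)$ and $\langle L_m^{d-1}\rangle\cdot H$. Then $P_1:=mP+\pi_1^*H$ satisfies
$$P_1^d\ge m^dP^d+dm^{d-1}P^{d-1}\cdot\pi_1^*H=m^d\vol(L)-o(m^{d-1}).$$

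The big divisor $K_{Y_1/Y}+P_1$ is the sum of $K_{Y_1}$ and a nef and big divisor, so it has a good minimal model. Let $Q$ be the pullback of the resulting semi-ample divisor to a common resolution $W$. Since $K_{Y_1/Y}$ is exceptional, $m\pi^*L-Q$ is $\Qq$-linearly equivalent to an effective divisor. Hence $P_1^d\le Q^d\le m^d\vol(L)$. Divisors contracted on the minimal model have degree zero against $Q^{d-1}$, so the Khovanskii--Teissier inequality gives
$$K_{W/Y}\cdot Q^{d-1}=Q^d-P_1\cdot Q^{d-1}\le Q^d-P_1^d=o(m^{d-1}).$$
Put $R=Q/m$. Then $R^d\to\vol(L)$, so $R^{d-1}\cdot N\to0$ by the orthogonality estimate $(R^{d-1}\cdot N)^2\le C(\vol(L)-R^d)$ of \cite[Theorem 4.1]{BDPP13}. A small perturbation by Kodaira's lemma makes $R$ ample.
\end{proof}

\begin{lem}\label{lem: approx}
Let $L$ be a big $\Rr$-Cartier divisor on a projective klt variety $X$. For every $\epsilon>0$ there is $0\le\Xi\sim_\Rr L$ such that $E(\Xi)\le\sigma_E(L)+\epsilon A_X(E)$ for all $E$ over $X$.
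\end{lem}
\begin{proof}
A resolution $Y\to X$ satisfies $A_Y\le CA_X$, so we may assume that $X$ is smooth. Fix a sufficiently ample $H$, and put $D=\lceil mL\rceil+H$ and $\mathfrak a=\mathcal J(\|D\|)$. By \cite[Section 11.2]{Laz04}, $\mathfrak a\otimes\mathcal O_X(D+H)$ is globally generated and $E(\mathfrak a)\le\sigma_E(D)\le m\sigma_E(L)$. A general section gives a divisor $\Xi_1$ with $E(\Xi_1)\le E(\mathfrak a)+A_X(E)$ for all $E$.

For a fixed large $m_0$ and every $m$, there is $0\le\Xi_2\sim_\Rr(m+m_0)L-D-H$. Its degree, hence its multiplicity at every point, is bounded independently of $m$. So $E(\Xi_2)\le C'A_X(E)$. Take $\Xi=(\Xi_1+\Xi_2)/(m+m_0)$ with $m\gg0$.
\end{proof}

\section{Semipositivity along boundary divisors}\label{sec: transfer}

\begin{thm}\label{thm: transfer}
Let $Y$ be a smooth projective variety, $\Ff$ a Pfaff field, and $M$ a nef $\Rr$-divisor. Let $S,B\ge0$ be such that $S$ has standard coefficients and $S+B$ is a boundary with snc support. Suppose that $K_Y+S+B+M$ is pseudo-effective, and put $L:=K_\Ff+S^\Ff+B+M$.
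\begin{enumerate}
\item $L$ is pseudo-effective.
\item If $E$ is a component of $\lfloor S\rfloor$ and $\sigma_E(K_Y+S+B+M)=0$, then $\sigma_E(L)=0$.
\end{enumerate}
By convexity, the same holds with $K_Y+S+B+M-\sum t_iN_i(S)$ in place of $L$.
\end{thm}

The use of regularized Monge--Amp\`ere equations with the Bochner formula follows \cite{CP16,Gue16}. The additional ingredients are the measure $\nu_1$ and the test function $w$ below.

\begin{proof}
For (1), we may assume by a limiting argument that $B$ is a $\Qq$-divisor and that $M$ is a general ample $\Qq$-divisor with small coefficients. Put $\Delta=S+B+M$. On an adapted cover $\rho$, the Pfaff field gives a non-zero map $\wedge^r\rho^*\Omega^1(Y,\Delta)\to\mathcal O(\rho^*(K_\Ff+\Delta^\Ff))$. By Theorem \ref{thm: quoted}(1) and the duality theorem of \cite{BDPP13}, $K_\Ff+\Delta^\Ff$ is pseudo-effective. Hence so is $L$.

For (2), suppose that $\sigma_E(L)>0$; then $d=\dim Y\ge2$. For a prime divisor $D$, let $s_D$ be its canonical section, with a smooth metric of curvature $\theta_D$ such that $|s_D|<1$. We normalize $dd^c\log|s_D|^2=[D]-\theta_D$. For $\tau>0$ put $|s_D|_\tau^2=|s_D|^2+\tau$. Then
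\begin{equation}\label{eq: smoothing}
\theta_D+dd^c\log|s_D|^2_\tau=\eta_D+\chi_D\theta_D,\qquad\eta_D\ge0,\quad\chi_D=\tau/|s_D|^2_\tau.
\end{equation}
We extend $|s_D|$ and $|s_D|_\tau$ multiplicatively, and $\theta_D$ and $\eta_D$ linearly, to $\Rr$-divisors.

\medskip

\noindent\textbf{Step 1}. We fix the data.

Add a small ample divisor to $M$. Then $L$ is big, $\sigma_E(L)>0$, and $E$ is not in the augmented base locus of $K_Y+S+B+M$. These conditions are open. So we may assume that $B$ and $M$ are $\Qq$-divisors, $M$ is ample, and $S=E+S_0$, where $S_0$ has standard coefficients and $\lfloor S_0+B\rfloor=0$. Put $\sigma_0=\sigma_E(L)$.

We will apply Lemma \ref{lem: fujita} with arbitrarily small $\varepsilon$. Call an object \emph{uniform} if it does not depend on $\varepsilon$ or on the resulting $W,R,N$. The degree of $R^{d-1}$ on a fixed ample divisor of $Y$ is uniformly bounded. So Siu's inequality gives a uniform ample $\Qq$-divisor $H$ on $Y$ such that $R\sim_\Qq\pi^*H+G$ with $G\ge0$.

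Write $S_0+B=\sum b_jD_j$. Adding a small multiple of $\sum dd^c|s_{D_j}|^{2(1-b_j)}$ to a K\"ahler form in $c_1(H)$ gives a K\"ahler current $T$ with bounded potential and cone singularities along $S_0+B$. Fix a small rational $\kappa>0$ such that $T\ge\kappa\theta_E$ and
$$K_Y+S+B+M\sim_\Qq F\sim_\Qq F_0+\kappa E,\qquad F,F_0\ge0,\quad E\not\subset\Supp F.$$
Fix a K\"ahler form $\omega_M\in c_1(M)$. Choose smooth volume forms so that
$$\nu^*=|s_{F-S-B}|^2dV,\qquad\nu_0=|s_{F_0+\kappa E-S-B}|^2dV_0$$
have Ricci form $\omega_M$ outside these divisors. The residue of $\nu^*$ on $E$ has finite mass $m_E>0$. With $\ell_Y=\log|s_E|^2$, there is $c'>0$ such that, outside $S+B$,
\begin{equation}\label{eq: cone}
(T+a\,d\ell_Y\wedge d^c\ell_Y)^d\ge c'a\,\nu^*\qquad(0<a\le1).
\end{equation}
All these objects are uniform.

Now fix $\varepsilon$ and take $\pi\colon W\to Y$ to be a log resolution of $S+B$. We use the same letters for pullbacks of forms and measures, and for the strict transforms of $E,S_0,B$. Constants $C$ may depend on $W$. Fix a K\"ahler form $\omega_0\in c_1(R)$ and rescale $\nu_0$ to have mass $R^d$.

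Put $G'=G+\kappa\pi^*E$ and $b=d\cdot\mult_EG'>0$. Since $L-\pi_*G$ is pseudo-effective, $b\le b_0$ for a uniform $b_0$. For small $\beta>0$ define on $W$
$$\nu_1=\beta|s_{G'}|^{2d\beta}\nu^*,\qquad\ell=\log|s_E|^2,\qquad x=-\beta\ell>0.$$
As $(Y,S+B)$ is plt, $\nu^*$ is locally integrable away from $E$. Transversally to $E$, the density of $\nu_1$ has the form $\beta|z|^{2b\beta-2}$. Integrating in $z$ first gives
\begin{equation}\label{eq: mass}
\int\nu_1\to\frac{m_E}{b},\qquad\int x\,\nu_1\to\frac{m_E}{b^2}\qquad(\beta\to0).
\end{equation}
Finally put $\Lambda=20db_0/\sigma_0$ and $\gamma=\Lambda\beta$.

\medskip

\noindent\textbf{Step 2}. We find a uniform $c_0>0$ such that, for small $\beta$ and all $c\in[c_0,2c_0]$, the solution of
\begin{equation}\label{eq: MA}
(\omega_0+dd^c\varphi)^d=e^{\gamma\varphi}(\nu_0+c\nu_1)
\end{equation}
satisfies $|\gamma\varphi|\le\frac1{30}$.

Choose $\phi\le0$ with $\omega_0+dd^c\phi=T+[G]$, and put $\phi'=\phi+\kappa\ell_Y$. Both are $\omega_0$-psh, and $\phi'-\log|s_{G'}|^2$ is bounded. The function $\psi=(e^{\beta\phi}+e^{\beta\phi'}-2)/\beta$ takes values in $[-2/\beta,0]$. Since $d\phi\wedge d^c\phi+d\phi'\wedge d^c\phi'\ge\frac{\kappa^2}2d\ell_Y\wedge d^c\ell_Y$, we have
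$$2\omega_0+dd^c\psi\ge e^{\beta\phi'}\Big(T+\frac{\beta\kappa^2}2\,d\ell_Y\wedge d^c\ell_Y\Big)$$
outside a divisor. So $\psi$ is $2\omega_0$-psh. By \eqref{eq: cone}, $(2\omega_0+dd^c\psi)^d\ge c_1\nu_1$ for small $\beta$, where $c_1=c'\kappa^2/4$.

Choose a uniform $h\in(0,\frac12)$ with $2\Lambda h\le\frac1{96}$ and $(1-2h)^d\ge e^{-1/96}$, and put $c_0=c_1h^d/2$. Let $\varphi_0\le0$ be a bounded solution of $(\omega_0+dd^c\varphi_0)^d=\nu_0$. Then
$$(1-2h)\varphi_0+h\psi-\frac1{96\gamma}$$
is a subsolution of \eqref{eq: MA}, and $\varphi_0-\inf\varphi_0$ is a supersolution. Hence $|\gamma\varphi|\le\frac1{48}+C\beta$.

\medskip

\noindent\textbf{Step 3}. We regularize the equation and construct a test function.

Write $\nu_i=|s_{D_i}|^2|s_{S_0}|^{-2}dV_i'$ for $i=0,1$, with $dV_i'$ smooth on $W$. The negative part of $D_i$ is at most $B+E+\Exc(\pi)$. From now on replace $|s_{D_i}|$ by $|s_{D_i}|_\tau$, keeping the notation $\nu_i$ and $\varphi$.

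Regard $W$ as an orbifold with branch divisor $S_0$. The new $\nu_i$ are smooth orbifold volume forms. By the Aubin--Yau theorem for orbifolds, $\omega=\omega_0+dd^c\varphi$ is an orbifold K\"ahler form, depending smoothly on $c$.

We write $o(1)$ for a quantity which tends to $0$ when first $\tau\to0$ and then $\beta\to0$, uniformly in $c\in[c_0,2c_0]$. As $\tau\to0$ the densities converge in some $L^p$ with $p>1$, so the solutions converge uniformly. Thus we may assume that $|\gamma\varphi|\le\frac1{24}$, and \eqref{eq: mass} holds up to $o(1)$. Let $\chi$ be the sum of the $\chi_D$ over all components of $D_0,D_1,B,E,\Exc(\pi)$. Then
\begin{equation}\label{eq: chi}
\int\chi\,\omega_0\wedge\omega^{d-1}=o(1).
\end{equation}
Indeed, $\chi$ is bounded and tends to $0$ locally uniformly outside a divisor, and every weak limit of $\omega_0\wedge\omega^{d-1}$ comes from a bounded potential, so it has no mass on divisors.

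Put $w=-c\gamma\,\partial\varphi/\partial c$ and $\rho=c\nu_1/(\nu_0+c\nu_1)\in[0,1]$. Differentiating \eqref{eq: MA} gives
\begin{equation}\label{eq: w}
dd^cw\wedge\omega^{d-1}=\frac\gamma d(w-\rho)\,\omega^d.
\end{equation}
So $\int w\,\omega^d=\int\rho\,\omega^d$, and $0\le w\le1$ by the maximum principle. At every point, $\int_{c_0}^{2c_0}w\,\frac{dc}c\le\frac1{12}$. Since $\log2>\frac23$, we may fix $c$, depending on $\beta$ and $\tau$, such that $\int xw\,\nu_1\le\frac18\int x\,\nu_1$. As $\frac12\le e^{\gamma\varphi}\le2$ and $\int x\,\nu_0=o(1)$, we get
\begin{equation}\label{eq: test}
\int x(\rho-w)\,\omega^d\ge\frac{c\,m_E}{4b^2}-o(1),\qquad\int\rho\,\omega^d\le\frac{2c\,m_E}b+o(1).
\end{equation}

\medskip

\noindent\textbf{Step 4}. Let $\xi\in H^0(W,\wedge^rT_W\otimes\mathcal O(K_{\Ff,W}))$ define $\Ff$. Fix a smooth metric on $K_{\Ff,W}$, and put $u=\log|\xi|^2_\omega+\epsilon_\Ff(E)\ell$. We show that
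\begin{equation}\label{eq: small}
\beta\int|u|\,\omega^d=o(1),\qquad\beta\int\big|\log|s_D|\big|\,\omega^d=o(1)\quad\text{for each prime divisor }D\ne E.
\end{equation}

For $0<a\le1$ put $m_a=a|s_E|^{2a-2}\omega_0^d$. Let $\Sigma$ be the support of $S_0+B+\Exc(\pi)$. Then $\omega^d\le Cf\cdot(m_\kappa+m_{b\beta})$, where $f=|s_\Sigma|^{-2e}$ for some $e<1$. Since $\Sigma+E$ is snc, $f$ is bounded in some $L^p(m_a)$ with $p>1$, independently of $a$.

Let $s$ be a holomorphic section of a vector bundle which does not vanish identically on $E$. A small negative power of $|s|$ is bounded in $L^1(m_a)$, as one sees on a log resolution. So $\log|s|$ is bounded in every $L^q(m_a)$, and so is $a\ell$. H\"older's inequality now gives the second estimate in \eqref{eq: small}.

The form $\hat\omega=\omega_0+d\ell\wedge d^c\ell$ is a smooth metric on $T_W(-\log E)$. Put $J=\omega^d/\hat\omega^d$. Comparing eigenvalues,
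$$|u|\le\big|\log|s_E^{\epsilon_\Ff(E)}\xi|^2_{\hat\omega}\big|+d^2\big(\log^+\tr_{\hat\omega}\omega+\log^+J^{-1}\big).$$
The first term has just been treated. For the second, use $ae^{a\ell}d\ell\wedge d^c\ell\le C\omega_0+dd^c(e^{a\ell}/a)$ to get
$$\int\tr_{\hat\omega}\omega\;m_a\le C\int ae^{a\ell}\,\omega\wedge\hat\omega^{d-1}\le C'R^d.$$
So $\log^+\tr_{\hat\omega}\omega$ is bounded in every $L^q(m_a)$. For the third, $\omega^d\ge\frac c2\nu_1$ gives
$$J\ge C^{-1}\beta\,e^{b\beta\ell}\,|s_D|^2\,\frac{|s_E|^2}{|s_E|^2+\tau}$$
for a fixed effective divisor $D$ not containing $E$. The contribution of the last factor tends to $0$ with $\tau$, by dominated convergence. Therefore $\limsup_{\tau\to0}\int|u|\,\omega^d\le C|\log\beta|$.

\medskip

\noindent\textbf{Step 5}. We apply the Bochner formula.

An upper bound for the Ricci forms of two volume forms is also an upper bound for the Ricci form of their sum. Hence \eqref{eq: smoothing} and \eqref{eq: MA} give
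$$\operatorname{Ric}\omega\le\Omega:=\omega_M+\eta_B+\eta_{E+\Exc(\pi)}+C(\beta+\chi)\omega_0.$$
Since $\Omega\ge0$, the eigenvalues of the mean curvature of $\wedge^rT$ are at most $\tr_\omega\Omega$. The section $s_{S_0^\Ff}\xi$ is holomorphic in the orbifold charts. If $\theta$ is the curvature of $K_{\Ff,W}+S_0^\Ff$, the Bochner formula gives the inequality of measures
\begin{equation}\label{eq: bochner}
\big(\theta+dd^c\log|s_{S_0^\Ff}\xi|_\omega^2+\Omega\big)\wedge\omega^{d-1}\ge0.
\end{equation}

Contracting $\Ff$ with top forms gives a twisted holomorphic form on $Y$, and pulling it back shows that $K_{\Ff,W}-\pi^*K_\Ff\le K_{W/Y}$. Therefore
$$K_{\Ff,W}+(E+S_0)^\Ff+B+\pi^*M\sim_\Qq R+N',$$
where $N'\le N+K_{W/Y}$ and $\sigma:=\mult_EN'=\mult_EN\ge\sigma_0$. Add $\epsilon_\Ff(E)[E]$ inside the bracket in \eqref{eq: bochner}, and use \eqref{eq: smoothing} for $B$. We obtain
\begin{equation}\label{eq: main}
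(\omega+[N']+dd^cg)\wedge\omega^{d-1}\ge-\big(\eta_{E+\Exc(\pi)}+C(\beta+\chi)\omega_0\big)\wedge\omega^{d-1},
\end{equation}
where, up to a fixed smooth function,
$$g=u+\log|s_{S_0^\Ff}|^2+\log|s_B|^2_\tau-\log|s_{N'}|^2-\varphi.$$

By \eqref{eq: small}, $\gamma g=\Lambda\sigma x-\gamma\varphi+o(1)$ in $L^1(\omega^d)$. We have $E\le N/\sigma_0$ and $\Exc(\pi)\le K_{W/Y}$. So by \eqref{eq: chi}, the right-hand side of \eqref{eq: main} has total mass at most $(1+\sigma_0^{-1})\varepsilon+o(1)$ in absolute value. Also $\int w\,[N']\wedge\omega^{d-1}\le\varepsilon$. Multiply \eqref{eq: main} by $w$, integrate by parts, and use \eqref{eq: w}:
$$\frac{\Lambda\sigma}d\int x(\rho-w)\,\omega^d\le2\int\rho\,\omega^d+(2+\sigma_0^{-1})\varepsilon+o(1).$$
By \eqref{eq: test} and the choice of $\Lambda$, the left-hand side is at least $5c\,m_E/b-o(1)$, while $2\int\rho\,\omega^d\le4c\,m_E/b+o(1)$. Hence
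$$c_0m_E/b_0\le(2+\sigma_0^{-1})\varepsilon.$$
The constants here are uniform and $\varepsilon$ is arbitrary, a contradiction.
\end{proof}

\section{Dlt modifications and Mori fiber spaces}\label{sec: models}

For algebraically integrable foliations, models of the following kind are constructed in \cite{Cas+24,Cas+25} by running a foliated MMP on a foliated log resolution. Theorem \ref{thm: transfer} lets us use an ordinary MMP on an ordinary log resolution instead.

\subsection{Dlt modifications}

\begin{prop}\label{prop: dlt}
Let $\Aa$ be an unmarked lc adjoint structure on $X$. There is a birational morphism $f\colon X'\to X$, with reduced exceptional divisor $S'$, such that $(X',S')$ is $\Qq$-factorial dlt and $K_{\Aa'}=f^*K_\Aa$. Here $\Aa'$ has marking $S'$, boundary $f_*^{-1}B$, and the same $\Ff_i,t_i,\Mm$ as $\Aa$.
\end{prop}
\begin{proof}
Let $\pi\colon Y\to X$ be a log resolution of $B$ to which $\Mm$ descends. Let $S$ be the reduced exceptional divisor and $B_Y=\pi_*^{-1}B$, and define $\Aa_Y$ accordingly. Then $K_{\Aa_Y}=\pi^*K_\Aa+\sum_{F\subset S}a(F,\Aa)F$.

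Run an MMP over $X$ for $D=K_Y+S+B_Y+\Mm_Y$ with scaling of an ample divisor $A$. It terminates or its scaling numbers tend to $0$ \cite[Lemma 4.4]{BZ16}. Let $X'$ be a model after the last divisorial contraction, and let $E\subset S$ survive on $X'$. We must show that $a(E,\Aa)=0$.

For every $\epsilon>0$, $E$ is not in the stable base locus of $D+\epsilon A$ over $X$. So $\sigma_E(D+\epsilon A+\pi^*H)=0$ for sufficiently ample $H$. By Theorem \ref{thm: transfer}, $\sigma_E(K_{\Aa_Y}+\epsilon A+\pi^*H)=0$. Fix $G\ge0$ such that $A+G$ is linearly equivalent to a pullback from $X$. Adding $\epsilon G$ and using \eqref{eq: sigma} gives $a(E,\Aa)\le\epsilon\mult_EG$. Now let $\epsilon\to0$.
\end{proof}

\subsection{Mori fiber spaces}

\begin{prop}\label{prop: mfs}
Let $\Bb$ be an adjoint structure on a $\Qq$-factorial variety $X$, with data $S,B,\Mm,t_i$. Suppose that $(X,S+B,\Mm)$ is generalized klt and that $a(\cdot,\Bb)\ge\epsilon_1A_X$ for some $\epsilon_1>0$. Let $H$ be an ample $\Rr$-divisor such that $K_\Bb+H$ is not pseudo-effective. Then for arbitrarily large numbers $\lambda$ there are a birational contraction $X\dashrightarrow X'$ and a $\Qq$-factorial Mori fiber space $X'\to Z$ such that:
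\begin{enumerate}
\item $(X',S'+B',\Mm)$ is generalized klt;
\item $K_{X'}+S'+B'+\Mm_{X'}$ and $K_{\Bb'}+H'$ are anti-ample over $Z$;
\item the structure $\Cc$ obtained from $\Bb'$ by multiplying all $t_i$ by $\frac\lambda{1+\lambda}$ is lc, and $K_\Cc$ is anti-ample over $Z$.
\end{enumerate}
Here primes denote pushforwards to $X'$.
\end{prop}
\begin{proof}
\noindent\textbf{Step 1}. We choose a boundary.

Put $K_0=K_X+S+B+\Mm_X$. Let $c>1$ be minimal such that $K_\Bb+cH$ is pseudo-effective. Choose a movable class $\alpha$ with $(K_\Bb+cH)\cdot\alpha=0$ and $H\cdot\alpha=1$. For small $e>0$ put $L=K_\Bb+(c+e)H$. Every component of $N_\sigma(L)$ is a component of $N_\sigma(K_\Bb+cH)$, so it has degree zero on $\alpha$.

Fix $\lambda_0$ with $\lambda_0L\sim_\Rr H_1+\Xi_1$, where $\Xi_1\ge0$ and both $H_1$ and $K_X+H_1$ are ample. Apply Lemma \ref{lem: approx} to $L$, with $\epsilon$ so small that $\lambda_0\epsilon<\min\{\epsilon_1,1-\|S+B\|\}$. This gives a divisor $\Xi$.

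Let $\pi\colon Y\to X$ be a log resolution of $S+B+\Xi$ to which $\Mm$ descends. Let $\Sigma$ be the reduced sum of the exceptional divisors and the strict transforms of the components of $N_\sigma(L)$. For a divisor $D$ on $X$, let $D^\circ$ be its strict transform with the components of $\Sigma$ removed. For $0\le s\le\lambda_0$, the coefficients of $(S+B+s\Xi)^\circ$ are less than $1$. Put
$$D(s)=K_Y+\Sigma+(S+B+s\Xi)^\circ+\Mm_Y.$$
The divisor $D(\lambda_0)$ is big, because $\lambda_0N_\sigma(\pi^*L)\le\pi^*\Xi_1$ and
$$K_Y+\Sigma+\lambda_0\Xi^\circ\ge\pi^*(K_X+\lambda_0\Xi)-\lambda_0N_\sigma(\pi^*L).$$
Let $\lambda\ge0$ be minimal such that $D(\lambda)$ is pseudo-effective.

\medskip

\noindent\textbf{Step 2}. We show that $\lambda\ge c/e$ and that $\Sigma\subset\Supp N_\sigma(D(\lambda))$.

Apply Theorem \ref{thm: transfer} with marking $\Sigma+S^\circ$. By part (1), the divisor
$$D'=\pi^*K_\Bb+\sum_{F\subset\Sigma}a(F,\Bb)F+\lambda\Xi^\circ$$
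is pseudo-effective. Its pushforward has degree $-c+\lambda e$ on $\alpha$, so $\lambda\ge c/e$.

Suppose that $\sigma_E(D(\lambda))=0$ for some $E\subset\Sigma$. By part (2), $\sigma_E(D')=0$. Add $(c+e)\pi^*H$ and $\lambda\sum_{F\subset\Sigma}F(\Xi)F$ to $D'$, and use \eqref{eq: sigma}. This gives
$$(1+\lambda)\sigma_E(L)+a(E,\Bb)\le\lambda E(\Xi)\le\lambda\sigma_E(L)+\lambda\epsilon A_X(E),$$
which contradicts $\lambda\epsilon<\epsilon_1$.

\medskip

\noindent\textbf{Step 3}. We run the MMP.

For small $\eta>0$ put $D_\eta(s)=D(s)-\eta\Sigma$; this is the canonical divisor of a generalized klt pair. Then $D_\eta(\lambda_0)$ is big. The divisor $D_\eta(\lambda)$ is pseudo-effective but not big, and its negative part contains every component of $\Sigma$. For small $\zeta>0$,
$$(1+\zeta)D_\eta(\lambda)=D_\eta\big(\lambda-\zeta(\lambda_0-\lambda)\big)+\zeta D_\eta(\lambda_0)\sim_\Rr K_Y+\Theta$$
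with $(Y,\Theta)$ klt and $\Theta$ big. So a $D_\eta(\lambda)$-MMP ends with a good minimal model. It contracts $\Sigma$, so this model is a birational contraction of $X$.

Over the ample model, $\Xi$ is big because $D_\eta(\lambda_0)$ is. Run a $K_0$-MMP over the ample model. It ends with a Mori fiber space $X'\to Z$ such that $(X',S'+B'+\lambda\Xi',\Mm)$ is generalized klt and $K_0'+\lambda L'\equiv_Z0$. In particular (1) holds and $K_0'$ is anti-ample over $Z$.

Fix $C_0$ with $K_0+C_0H$ ample. For a curve $\gamma$ in a fiber we have $\lambda L'\cdot\gamma\le C_0H'\cdot\gamma$. Hence
$$(K_{\Bb'}+H')\cdot\gamma\le\big(C_0/\lambda-(c-1)\big)H'\cdot\gamma,$$
which is negative for small $e$. This proves (2).

Since $K_\Bb+(c+e)H-\Xi\sim_\Rr0$, formula \eqref{eq: ld} and the negativity lemma give
$$a(E,\Bb')+E(\Xi')=a(E,\Bb)+E(\Xi)+(c+e)\big(E(H')-E(H)\big)\ge0$$
for every $E$. Now $(1+\lambda)K_\Cc=K_0'+\lambda K_{\Bb'}$. So $(1+\lambda)a(E,\Cc)$ is the sum of $\lambda\big(a(E,\Bb')+E(\Xi')\big)$ and the log discrepancy of $E$ for $(X',S'+B'+\lambda\Xi',\Mm)$. This proves (3).
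\end{proof}

\section{Uniform perturbation on Fano type varieties}\label{sec: perturb}

\subsection{Integral divisors}

\begin{defn}
Let $(X,\Delta)$ be an lc pair. A $\Qq$-divisor $G\ge0$ is \emph{$\Delta$-integral} if it has no common component with $\lfloor\Delta\rfloor$ and $G=P+\dv(g)$, where $P$ is an integral divisor, $g\in\mathbb C(X)^\times\otimes\Qq$, and $F(g):=\operatorname{ord}_F(g)\in\Zz$ for every lc place $F$. An $\Rr$-Cartier divisor $\Phi$ is \emph{$\Delta$-nonnegative} if $F(\Phi)\ge0$ for every lc place $F$. Equivalently, $(X,\Delta-\eta\Phi)$ is sub-lc for small $\eta>0$.
\end{defn}

Integrality is preserved by pushforward along birational contractions which are crepant for $(X,\Delta)$, and by strict transform along extractions of lc places. Both conditions can be tested on the finitely many lc places appearing on a log resolution of all the divisors involved, since the other lc places are monomial in these. Hence both pass to the general fiber of a contraction. When we restrict to a general fiber of Fano type, we always replace it by a small $\Qq$-factorialization.

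\begin{thm}\label{thm: perturb}
Fix positive integers $d,n$, a bounded ACC set $I\subset\Rr$ containing $0$, and a bounded DCC set $J\subset(0,\infty)$. There is $\delta>0$ with the following property. Let $X$ be a projective $\Qq$-factorial variety of Fano type with $\dim X\le d$, and let $(X,\Delta)$ be lc with $n(K_X+\Delta)\sim0$. Let
$$\Phi=C-\sum\tau_jG_j,\qquad\bar\Phi=\bar C-\sum\bar\tau_jG_j,$$
where the $G_j$ are finitely many $\Delta$-integral divisors and
\begin{itemize}
\item $C$ and $\bar C$ are supported on $\Supp\Delta$, the coefficients of $\bar C$ lie in $I$, and $\|C-\bar C\|\le\delta$;
\item $\bar\tau_j\in J$ and $|\tau_j-\bar\tau_j|\le\delta$.
\end{itemize}
Suppose that $\Phi$ is $\Delta$-nonnegative. Then:
\begin{enumerate}
\item $\bar\Phi$ is $\Delta$-nonnegative;
\item if $\Phi\equiv0$, then $\bar\Phi$ is pseudo-effective.
\end{enumerate}
\end{thm}

In bounded families, the next lemma takes the place of a bound on the denominators of the $G_j$.

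\begin{lem}\label{lem: descent}
Let $(V,\Sigma)$ vary in a bounded family of log smooth projective pairs with $\Sigma$ reduced. Suppose we are given boundedly many $\Qq$-divisors $\Xi\ge0$ of bounded degree, with $F(\Xi)\in\Zz$ for every lc place $F$. After boundedly many blow-ups of strata, the components $F_b$ of the total transform of $\Sigma$ satisfy
$$F_b(\Xi)\le c_2,\qquad0\le E(\Xi)-\sum_bE(F_b)F_b(\Xi)\le c_2A_{V,\Sigma}(E)$$
for each $\Xi$ and every $E$ over $V$. The constant $c_2$ depends only on the bounds.
\end{lem}
\begin{proof}
Choose a very ample $H$ of bounded degree such that $H-F$ is very ample for every component $F$ of $\Sigma$. Let $T$ be a component of $F_1\cap\dots\cap F_l$, and let $v\in\Rr^l_{>0}$ define a monomial valuation along $T$. Define a finite morphism $\phi\colon V\to\mathbb P^{\dim V}$ by the divisors $F_b+H_b$, where $H_b\in|H-F_b|$ is general and $1\le b\le l$, together with general members of $|H|$. Then $v$ restricts to a monomial valuation on projective space, and $\Xi\le\phi^*\phi_*\Xi$.

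Suppose that the entries of $v$ are linearly independent over $\Qq$. Near $v$, the values on $\Xi$ and on $\phi^*\phi_*\Xi-\Xi$ are linear functions $\langle u,\cdot\rangle$ and $\langle u',\cdot\rangle$ with $u,u'\in\Qq^l_{\ge0}$. The entries of $u+u'$ are at most $\deg\phi_*\Xi$, so $u$ is bounded. Since $\langle u,\cdot\rangle$ is integral on the lattice points of an open cone, $u\in\Zz^l$. So there are only finitely many possibilities for the concave function $v\mapsto v(\Xi)$. Boundedly many blow-ups of strata make all these functions linear.

On the resulting model, the pullback of $\Xi$ is $\sum F_b(\Xi)F_b+\Xi^\circ$, where $\Xi^\circ\ge0$ has bounded degree and contains no stratum. The multiplicities of $\Xi^\circ$ and of its restrictions to the strata are at most some $c_2$. By inversion of adjunction, the pair with boundary $\sum F_b+\Xi^\circ/c_2$ is lc. This is the second assertion, and the first follows from the bound on $u$.
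\end{proof}

\subsection{Proof of Theorem \ref{thm: perturb}}

\begin{proof}[Proof of Theorem \ref{thm: perturb}]
We use induction on $d$, for all $n,I,J$ at once. We take $\delta<\min\{1,\frac12\min J\}$, so all $\tau_j$ are bounded away from $0$. Write $c_D$ and $\bar c_D$ for the coefficients of $C$ and $\bar C$.

\medskip

\noindent\textbf{Step 1}. Assuming that (1) fails, we construct a plt blow-up.

Move $\Phi$ towards $\bar\Phi$ for as long as it stays $\Delta$-nonnegative. We may then assume that some lc place $F$ satisfies
\begin{equation}\label{eq: bad}
F(\Phi)=0>F(\bar\Phi).
\end{equation}
If $F$ lies on $X$, then $\bar c_F\in[-\delta,0)$, which is impossible for small $\delta$. So $F$ is exceptional.

Let $Y_1\to X$ be a $\Qq$-factorial extraction of $F$ alone, and let $F'$ be an lc place of $(Y_1,F)$. Its center is not in the strict transform of $\Delta$, so $F'(\Phi)=-\sum\tau_jF'(G_{j,Y_1})$. This is non-negative, so all $F'(G_{j,Y_1})$ vanish. Thus $F'(\bar\Phi)=F(\bar\Phi)F'(F)$, and $F'$ also satisfies \eqref{eq: bad}.

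Take a $\Qq$-factorial dlt modification of $(Y_1,F)$ and run its MMP over $X$. Since $X$ is $\Qq$-factorial klt, the MMP ends with $X$ \cite[Theorem 1.8]{Bir12}, and its last step is divisorial. (The same device is used in \cite[Lemma 4.5]{LMX24}.) This last step $\pi\colon Y\to X$ contracts a divisor $S$ which satisfies \eqref{eq: bad}. The pair $(Y,S)$ is plt, and $-S$ and $-(K_Y+S)$ are ample over $X$. The strict transform $\Phi_Y$ equals $\pi^*\Phi$, and the strict transform $\bar\Phi_Y=\pi^*\bar\Phi-S(\bar\Phi)S$ is anti-ample over $X$.

\medskip

\noindent\textbf{Step 2}. We prove (1) by restricting to $S$.

Write $K_S+\Delta_S=\pi^*(K_X+\Delta)|_S$. Then $n(K_S+\Delta_S)\sim0$, and $\Phi_Y|_S$ is $\Delta_S$-nonnegative by adjunction. Let $Q$ be a prime divisor on $S$. There is an integer $m_Q$ such that $m_Q$ times any integral divisor on $Y$ is Cartier at the generic point of $Q$, and
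$$\mult_Q\Delta_S=1-\frac1{m_Q}+\frac1{m_Q}\sum_Dk_D\mult_D\Delta,\qquad k_D:=m_Q\mult_Q(D_Y|_S)\in\Zz_{\ge0}.$$
Here $D$ runs over the components of $\Delta$. Hence $\sum k_D\le n$, and $m_Q\le n$ unless $Q\subset\lfloor\Delta_S\rfloor$.

Write $G_{j,Y}=P_j+\dv(g_j)$ as in the definition. Multiplying $g_j$ by a rational function, we may assume that $S(g_j)=0$. On a log resolution, the lc places on the strict transform of $S$ are cut out by lc places of $(X,\Delta)$. So $g_j|_S$ has integral order at every lc place of $(S,\Delta_S)$. It follows that
$$G_{j,Y}|_S=\frac1{n!}G_j^S+\sum_{Q\subset\lfloor\Delta_S\rfloor}\frac{l_{j,Q}}{m_Q}Q,$$
where $G_j^S$ is $\Delta_S$-integral and $l_{j,Q}\in\Zz_{\ge0}$. Put $l_{j,Q}=0$ for the other $Q$. Then
$$\Phi_Y|_S=\sum_Q\frac{x_Q}{m_Q}Q-\sum_j\frac{\tau_j}{n!}G_j^S,\qquad x_Q=\sum_Dk_Dc_D-\sum_jl_{j,Q}\tau_j,$$
and the same formula holds with bars. The first sum is supported on $\Supp\Delta_S$.

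For $Q\subset\lfloor\Delta_S\rfloor$ we have $x_Q\ge0$, so $\sum_jl_{j,Q}$ is bounded. Thus all $\bar x_Q$ lie in a fixed bounded ACC set, and $|x_Q-\bar x_Q|=O(\delta)$. For small $\delta$ this forces $\bar x_Q\ge0$ when $Q\subset\lfloor\Delta_S\rfloor$. For the other $Q$ we have $m_Q\le n$. Therefore the numbers $\bar x_Q/m_Q$ lie in a fixed bounded ACC set.

A general fiber of the Stein factorization of $S\to\pi(S)$ is of Fano type, and its dimension is positive and less than $d$. On it, $\Phi_Y$ is numerically trivial and $-\bar\Phi_Y$ is big. For small $\delta$ this contradicts (2) in lower dimension. So (1) holds.

\medskip

\noindent\textbf{Step 3}. Assuming that (2) fails, we find a bounded birational model.

Since $X$ is of Fano type, $\Phi\sim_\Rr0$, so the numbers $E(\Phi)$ do not change under birational contractions. Run a $\bar\Phi$-MMP and restrict to a general fiber of the resulting Mori fiber space. We may thus assume that $-\bar\Phi$ is big and $\dim X>0$.

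Let $\delta_1$ work for (1) in dimension $d$ and for (2) in lower dimension, and assume that $\delta\le\delta_1$. Put $c_3=n(1+\sup_{c\in I}|c|)$ and fix $0<\epsilon<\min\{1/n,\delta_1/c_3\}$. Let $\pi\colon Y\to X$ be a $\Qq$-factorial extraction of exactly the exceptional divisors $F$ with $A_X(F)\le\epsilon$. These are lc places, because $nA_{X,\Delta}$ is integral. So $Y$ is $\epsilon$-lc and of Fano type, and
$$0\le F(\Phi)\le F(C)\le c_3F(\Delta)=c_3A_X(F)\le\delta_1.$$
Thus $\pi^*\Phi$ and the strict transform $\bar\Phi_Y$ satisfy the hypotheses with $\delta_1$. By (1), $\bar\Phi_Y\le\pi^*\bar\Phi$, so $-\bar\Phi_Y$ is big.

Run a $K_Y$-MMP to a Mori fiber space $X'\to Z$. If $\dim Z>0$, its general fiber contradicts the induction hypothesis. So $X'$ is an $\epsilon$-lc Fano variety of Picard number one. Let $(X',\Delta')$ be the crepant model of $(X,\Delta)$. By Theorem \ref{thm: quoted}(4), $(X',\Supp\Delta')$ lies in a bounded family which is independent of $\delta$.

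\medskip

\noindent\textbf{Step 4}. We prove (2).

Suppose that there is a sequence of counterexamples as in Step 3 with $\delta\to0$. We omit the index and pass to subsequences freely. The pushforward of $\pi^*\Phi$ to $X'$ is
$$\Phi'=\sum_ac_aD_a-\sum_j\tau_jG_j',$$
where the $D_a$ are the components of $\Delta'$, the $c_a$ are bounded, and each $G_j'=P_j'+\dv(g_j)$ is $\Delta'$-integral. The degrees of the $G_j'$ are integers and $\Phi'\equiv0$. So only boundedly many $G_j'$ are non-zero, say those with $j\le l$, and their degrees are bounded.

Take a bounded log resolution $V\to X'$ of $\Delta'$, and let $\Sigma$ be the sum of the lc places on $V$. There is a fixed $p$ such that the pullback of any integral divisor on $X'$ has coefficients in $\frac1p\Zz$. Indeed, these coefficients solve an integral linear system whose matrix is a bounded invertible intersection matrix of exceptional divisors with contracted curves. Apply Lemma \ref{lem: descent} to the pullbacks of $pD_a$ and $pG'_j$, obtaining lc places $F_b$.

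We may assume that the ranges of $a$ and $b$, the number $l$, the degrees of $D_a$ and $G_j'$, and the numbers $F_b(D_a)$ and $F_b(G_j')$ are constant. We may also assume that $c_a\to c_a^\infty$, and that $\bar\tau_j$ is non-decreasing with limit $\tau_j^\infty$ for $j\le l$. For $j>l$ put $\tau_j^\infty=\bar\tau_j$. Define
$$\Phi^\infty=\sum_ac_a^\infty D_a-\sum_{j\le l}\tau_j^\infty G'_j.$$
This divisor has degree zero, so $\Phi^\infty\sim_\Rr0$. The numbers $F_b(\Phi^\infty)$ are constant, and $0\le F_b(\Phi')\to F_b(\Phi^\infty)$.

Let $E$ be any prime divisor on $X$. Then $A_{V,\Sigma}(E)\le nA_{X,\Delta}(E)\le n$. Put $m_b=E(F_b)\in\Zz_{\ge0}$ and
$$e_a=E(D_a)-\sum_bm_bF_b(D_a),\qquad y_j=E(G_j)-E(G_j')+\sum_bm_bF_b(G_j').$$
These numbers lie in $\frac1p\Zz$, because $E(g_j)$ cancels in $y_j$. By Lemma \ref{lem: descent}, the $e_a$ are bounded and the $y_j$ are bounded below. Moreover $y_j\ge0$ for $j>l$. The equality $E(\Phi)=E(\Phi')$ reads
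$$c_E=\sum_bm_bF_b(\Phi')+\sum_ac_ae_a+\sum_j\tau_jy_j.$$
Hence $\sum|y_j|$ is bounded, and so is $m_b$ whenever $F_b(\Phi^\infty)>0$. It follows that
$$c_E^\infty:=\sum_bm_bF_b(\Phi^\infty)+\sum_ac_a^\infty e_a+\sum_j\tau_j^\infty y_j$$
lies in a fixed DCC set, and that $c_E^\infty\le\bar c_E+o(1)$ uniformly in $E$. The differences $\bar c_E-c_E^\infty$ lie in a fixed ACC set. So far enough along the sequence, $c^\infty_E\le\bar c_E$ for all $E$. Then
$$E(\Phi^\infty)=c_E^\infty-\sum_j\tau_j^\infty E(G_j)\le\bar c_E-\sum_j\bar\tau_jE(G_j)=E(\bar\Phi).$$
Thus $\bar\Phi\ge\sum_EE(\Phi^\infty)E\sim_\Rr0$ on $X$, which is impossible since $-\bar\Phi$ is big.
\end{proof}

\section{Proofs of Theorems \ref{thm: global acc}, \ref{thm: rounding} and Corollary \ref{cor: pet}}\label{sec: proofs}

We first replace Pfaff fields and nef parts by $\Delta$-integral divisors.

\begin{lem}\label{lem: integral}
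Let $X\to Z$ be a contraction of projective varieties, where $X$ is $\Qq$-factorial klt and $-K_X$ is ample over $Z$. Let $\Delta$ be a horizontal $\Qq$-boundary such that $(X,\Delta)$ is lc and $K_X+\Delta\sim_\Qq0$ over a dense open set $U\subset Z$. Let $(P,p)$ be either $(-N_i(\lfloor\Delta\rfloor),p_i)$ or $(\Mm_{j,X},\,F\mapsto\mult_F\Mm_j)$. After shrinking $U$, there is $g\in\mathbb C(X)^\times\otimes\Qq$ such that, over $U$,
$$G:=P+\dv(g)\ge0,\qquad F(g)=-p(F)\text{ for every lc place }F.$$
In particular, $G$ is $\Delta$-integral over $U$.
\end{lem}
\begin{proof}
Let $V\to X$ be a log resolution of $\Delta$ and $P$ to which $\Mm_j$ descends, and let $\Sigma$ be the sum of the horizontal lc places on $V$. Log tangent bundles pull back isomorphically under blow-ups of strata. So after such blow-ups, the twisted section of $\wedge^rT_V(-\log\Sigma)$ defining $\Ff_i$ vanishes identically on no stratum. Then $p$ and $F\mapsto F(P)$ are linear on the cone of monomial valuations of each stratum.

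Let $V'\to V$ be a sequence of blow-ups of strata which extracts the sum of the generators of each of these cones. Let $\Sigma'$ be the reduced total transform of $\Sigma$. Let $B'$ be the strict transform of $\Delta-\lfloor\Delta\rfloor$ plus the horizontal exceptional divisors of $V'\to X$ outside $\Sigma'$.

Let $H$ be the pullback of a sufficiently ample divisor on $Z$. Then $K_{V'}+\Sigma'+B'+H$ is $\Qq$-linearly equivalent to an effective divisor containing no component of $\Sigma'$. By Theorem \ref{thm: transfer}, $L=K_{\Ff_i,V'}+\Sigma'^{\Ff_i}+B'+H$ is pseudo-effective and $\sigma_F(L)=0$ for all $F\subset\Sigma'$. In the second case the same is true of the nef divisor $L=\Mm_{j,V'}$.

Over $U$, let $W\to X$ be a $\Qq$-factorial extraction of exactly the exceptional components of $\Sigma'$. Let $P_W$ be the divisor which pushes forward to $P$ and has coefficient $p(F)$ at each $F\subset\Sigma'$. Over $U$ it is $\Qq$-linearly equivalent to the pushforward of $L$. Since $W$ is of Fano type over $U$, its relative Cox ring is finitely generated \cite{BCHM10}. So the classes of effective divisors containing no component of $\Sigma'$ form a closed rational polyhedral cone, and this cone contains $P_W$. After shrinking $U$ we get $g$ such that $P_W+\dv(g)\ge0$ and $F(g)=-p(F)$ for all $F\subset\Sigma'$.

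On each cone of $\Sigma$, the function $F(g)+p(F)=F(G)-F(P)+p(F)$ is concave and homogeneous. It vanishes at the generators and at their sum, so it vanishes identically.
\end{proof}

\begin{prop}\label{prop: curve}
Given $d$ and a DCC set $\Gamma\subset(0,1]$, there is $0<\delta<\frac14\min\Gamma$ with the following property. Let $X$ be a projective $\Qq$-factorial klt variety of dimension $d$, and let $(X,S)$ be lc with $S$ reduced. Let $\Aa'$ be an lc adjoint structure with marking $S$ and coefficient vector $v'$, such that $K(v')$ is not pseudo-effective. Let $v^+$ be a vector with entries in $\Gamma$ and $\|v^+-v'\|\le\delta$. Then there is a movable curve $\gamma$ on $X$ such that the affine function $v\mapsto K(v)\cdot\gamma$ is non-decreasing in each entry, and
$$K(v')\cdot\gamma<0,\qquad K(v^+)\cdot\gamma\le0.$$
\end{prop}
We do not require that $\sum t_i^+\le1$.
\begin{proof}
Fix an integer $q\ge2/\min\Gamma$, and let $n$ be given by Theorem \ref{thm: quoted}(3). Since $\sum t_i'\le1$, we have $k\le q$.

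Let $\eta=1/m$ with $m\gg n$. Let $\Bb$ be the structure with coefficient vector $(1-\eta)v'$ and marking $(1-\eta)S$. Scaling $v'$ gives log discrepancies at least $\eta A_{X,S}$, and scaling $S$ then adds at least $\eta^2E(S)$. So $a(\cdot,\Bb)\ge\eta^2A_X$. By Lemma \ref{lem: monotone}, the generalized pair underlying $\Aa'$ is lc, so the one underlying $\Bb$ is klt.

Fix an ample $H$ such that $K(v')+2H$ is not pseudo-effective. For large $m$, both divisors $H\pm(K_\Bb-K(v'))$ are ample. Apply Proposition \ref{prop: mfs} to $\Bb$ and $H$, obtaining $X'\to Z$ and $\Cc$. For large $m$ and $\lambda$, we have $\eta\le\delta$, and the coefficients of $\Cc$ are within $2\delta$ of $v^+$.

Let $\gamma$ be a general complete intersection curve in a general fiber. It lies in the locus where $X'\dashrightarrow X$ is an open immersion, so it is a movable curve on $X$ with the same intersection numbers. We have $K(v')\cdot\gamma<(K_\Bb+H)\cdot\gamma<0$.

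From now on we work on $X'$ over a small open subset of $Z$, and write $S$ for the pushforward of $S$. Let $B,t_i,\mu_j$ be the data of $\Cc$, and $S_\eta=(1-\eta)S$ its marking. Apply Theorem \ref{thm: quoted}(3) to $\Theta=S_\eta+\frac1q\Supp B$ to get $\Delta$. Then $\Supp B\subset\Supp\Delta$, and $\Delta\ge S$ because $m>n$.

Lemma \ref{lem: integral} gives $\Delta$-integral divisors $G_i\sim_\Qq-N_i(\lfloor\Delta\rfloor)$ and $\tilde G_j\sim_\Qq\Mm_{j,X'}$. For a divisor $D$ write $D^{(i)}=D-D^{\Ff_i}$. Then
$$-N_i(S)\sim_\Qq G_i+(\lfloor\Delta\rfloor-S)^{(i)}\ge0.$$
This proves that $K(v)\cdot\gamma$ is non-decreasing in $t_i$, and it is clearly non-decreasing in the other entries.

Put
$$C=\Delta-S_\eta-B-\sum t_i(\lfloor\Delta\rfloor-S_\eta)^{(i)},\qquad\Phi=C-\sum t_iG_i-\sum\mu_j\tilde G_j.$$
Then $\Phi\sim_\Rr-K_\Cc$. By \eqref{eq: ld} and Lemma \ref{lem: integral}, $F(\Phi)=a(F,\Cc)\ge0$ for every lc place $F$ of $(X',\Delta)$.

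Define $\bar C$ and $\bar\Phi$ by the same formulas with $S$ and $v^+$, so that $\bar\Phi\sim_\Rr-K(v^+)$. Each coefficient of $\bar C$ is an element of $\frac1n\Zz\cap[0,1]$ minus a sum of at most $q+1$ elements of $\Gamma$. So it lies in a fixed bounded ACC set. Also $\|C-\bar C\|=O(\delta)$. Hence, for small $\delta$, Theorem \ref{thm: perturb} applies on a general fiber.

On that fiber, $\Phi$ and $\bar\Phi$ are numerically multiples of the anticanonical class, and $\Phi\cdot\gamma>0$. Suppose that $\bar\Phi\cdot\gamma<0$. Then some convex combination of $\Phi$ and $\bar\Phi$ is numerically trivial. It is $\Delta$-nonnegative by Theorem \ref{thm: perturb}(1). By Theorem \ref{thm: perturb}(2), $\bar\Phi$ is pseudo-effective on the fiber, a contradiction. So $K(v^+)\cdot\gamma\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: rounding}]
The conclusions are preserved by pushforward, so we may pass to the model of Proposition \ref{prop: dlt}. Thus $X$ is $\Qq$-factorial and $\Aa$ has a reduced marking $S$ with $(X,S)$ dlt. By Lemma \ref{lem: monotone}, every vector $0\le v'\le v$ defines an lc structure.

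Let $\delta_0$ be given by Proposition \ref{prop: curve}. Divide $(0,1]$ into finitely many intervals of length less than $\delta_0$. For each interval which meets $\Gamma$, put into $\Gamma_0$ the smallest element of $\Gamma$ in that interval, and also the largest one if it exists.

(1) Suppose that $v^\flat\le v'\le v$ and that $K(v')$ is not pseudo-effective. Define $v^+$ by keeping the entries of $v$ which lie in $\Gamma_0$, and replacing each other entry by a larger element of $\Gamma$ in the same interval. Let $\gamma$ be given by Proposition \ref{prop: curve}. Then
$$0\le K(v)\cdot\gamma\le K(v^+)\cdot\gamma\le0.$$
So $K(\cdot)\cdot\gamma$ does not depend on the entries in which $v$ and $v^+$ differ. The vectors $v'$ and $v$ differ only in these entries. Hence $K(v')\cdot\gamma=0$, a contradiction.

(2) Take $\delta=\delta_0/2$ and put $v''=2v'-v$. If $K(v'')$ were not pseudo-effective, Proposition \ref{prop: curve} with $v^+=v$ would give a movable curve on which the big divisor $K(v)$ is non-positive. So $K(v')=\frac12(K(v)+K(v''))$ is big.
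\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: global acc}]
We use the set $\Gamma_0$ and the model of the previous proof. Any one coefficient outside $\Gamma_0$ can be lowered without losing pseudo-effectivity. For the coefficient of a component $D$ of $B$, this would make $-D$ pseudo-effective, which proves (1). For $\mu_j$, it makes $-\Mm_{j,X}$ pseudo-effective, so the b-nef b-divisor $\Mm_j$ is numerically trivial. For $t_i$, it makes $N_i(S)$ pseudo-effective, and $N_i(S)$ pushes forward to $K_X-K_{\Ff_i}$ on the original variety.

Finally let $k=1$ and $t_1\notin\Gamma_0$; then $t_1<1$. The generalized pair $(X,S+B,\Mm)$ is lc, and $K_X+S+B+\Mm_X\equiv t_1N_1(S)$ is pseudo-effective. Theorem \ref{thm: transfer}(1), applied on a log resolution, shows that
$$K_{\Ff_1}+S^{\Ff_1}+B+\Mm_X\equiv(t_1-1)N_1(S)$$
is pseudo-effective. Hence $N_1(S)\equiv0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: pet}]
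Suppose that $0<s_1<s_2<\cdots$ are thresholds. The structures at these thresholds are lc, have pseudo-effective canonical divisors, and have coefficients in one DCC set. Let $\Gamma_0$ be the finite set which Theorem \ref{thm: rounding} attaches to it. In case (2), the minimality of $s_n$ gives $s_n\in\Gamma_0$ for all $n$, which is absurd. In case (1), it gives a component of $D$ whose coefficient $b_n+s_nd_n$ in $B+s_nD$ lies in $\Gamma_0$. Along a subsequence, $b_n$ and $d_n>0$ are non-decreasing, so these coefficients strictly increase. This is again absurd.
\end{proof}

\end{document}
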